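\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbf{C}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\begin{center}
{\Large Existence of and Convergence to Non-Equilibrium Stationary States
for the Discrete Nonlinear Schr\"odinger Equation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the discrete nonlinear Schr\"odinger equation on a finite lattice whose
boundary is coupled to Langevin reservoirs with arbitrary temperatures and chemical
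potentials. For chains of any length, and for boxes in any dimension with reservoirs on
one face or on two opposite faces, we prove that there is a unique stationary state and
that it attracts every initial condition. If the deepest site is at distance $D\ge2$ from
the reservoirs, the convergence has rate $\exp(-ct^{2/(2D-1)})$, and the exponent in our
bound is optimal. The proof controls the high energy dynamics by its zero temperature
part. A normal form along each ray in action space gives the dissipation, and finitely
many rays are assembled into a Liapunov function.
\end{abstract}

\section{Introduction}

A system placed between unequal reservoirs is expected to settle into a stationary state
which carries steady currents. There is no formula for this state. When the reservoirs act
only on the boundary, even its existence has to be extracted from the dynamics: one must
show that energy which has entered the bulk comes back. For oscillator chains this is well
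understood if, at high energy, the coupling between neighbors is at least as strong as the
on-site force \cite{EPR,RT,CEHR}; see \cite{GLM} for a recent survey.

We consider here the discrete nonlinear Schr\"odinger equation (DNLS), a standard model
for coupled optical waveguides and for Bose gases in optical lattices. It conserves mass as
well as energy, so a reservoir imposes a chemical potential as well as a temperature. Its
nonlinearity is on-site, and above a certain energy density the mass condenses into
breathers, which are localized and rapidly rotating excitations \cite{RCKG}. The
boundary-driven DNLS has been studied numerically for more than a decade
\cite{ILP,ILLP}. Tall breathers relax extremely slowly \cite{ICOPP}, and in a stochastic
model with the same conservation laws, reservoirs at positive temperature can drive the
bulk into the condensed phase \cite{GIP}. It is therefore not clear that a stationary state
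exists, since a breather fed by the currents might grow forever. We show that this does not
happen.

Let $\Lambda$ be a finite set of sites and $h=(h_{jk})$ a Hermitian matrix. Two distinct
sites are neighbors if $h_{jk}\ne0$, and we suppose that the resulting graph is connected.
For $z\in\C^\Lambda$ we put $I_j=|z_j|^2$ and
\[
H=H_0+H_1,\qquad H_0=\frac12\sum_j I_j^2,\qquad H_1=\sum_{j,k}h_{jk}\bar z_jz_k .
\]
The reservoirs act on a non-empty proper subset $B\subset\Lambda$. With
$\partial_j=\partial/\partial z_j$ and $\bar\partial_j=\partial/\partial\bar z_j$, the
equations of motion are those of \cite{ILLP}:
\begin{equation}\label{sde}
\begin{aligned}
dz_j&=i\bar\partial_jH\,dt, && j\notin B,\\
dz_b&=i\bar\partial_bH\,dt-\gamma_b(\bar\partial_bH-\mu_bz_b)\,dt
+\sqrt{\gamma_bT_b}\,d\omega_b, && b\in B .
\end{aligned}
\end{equation}
The real and imaginary parts of the $\omega_b$ are independent standard Wiener processes.
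If all $(T_b,\mu_b)$ are equal to $(T,\mu)$, the Gibbs density
$\exp(-(H-\mu\sum_jI_j)/T)$ is stationary.

Let $\Lambda_m$, $m=0,\dots,D$, be the layer of sites at distance $m$ from $B$, where
$D\ge1$ is the largest such distance. We make two assumptions.

\begin{itemize}
\item {\bf H1 Reservoirs}: For each $b\in B$ we have $\gamma_b>0$, $T_b>0$ and
$\mu_b\in\mathbf R$.
\item {\bf H2 Non-degeneracy of the layers}: For $m=1,\dots,D$ the block
$K_m=(h_{jk})_{j\in\Lambda_{m-1},\,k\in\Lambda_m}$ is injective as a map
$\C^{\Lambda_m}\to\C^{\Lambda_{m-1}}$.
\end{itemize}

Condition {\bf H2} holds if each site of $\Lambda_m$ has a neighbor in $\Lambda_{m-1}$
which has no other neighbor in $\Lambda_m$. This is the case for a chain with a reservoir at
one or both ends. It is also the case for a box in $\mathbf Z^d$ with nearest neighbor
hopping, when $B$ is one face or two opposite faces. The signs and phases of the hopping
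terms are arbitrary, and so are the on-site terms $h_{jj}$. Focusing, defocusing and
disordered lattices are thus all included.

\begin{theorem}\label{main1}
Under {\bf H1} and {\bf H2}, Eq.~\eqref{sde} has exactly one stationary probability measure
$\pi$. For every initial condition $z$ and every measurable $f$ of at most polynomial
growth,
\[
\lim_{t\to\infty}\frac1t\int_0^tf(z(s))\,ds=\int f\,d\pi\quad\text{almost surely}.
\]
If $|f|\le1$, then
\[
\Big|\bE_z[f(z(t))]-\int f\,d\pi\Big|\le C(z)\,e^{-ct^\alpha},\qquad
\alpha=\min\Big\{1,\frac2{2D-1}\Big\}.
\]
\end{theorem}

A more precise statement is given in Section~\ref{results}. There we also show that the
exponent is optimal for $D\ge2$, and we treat reservoirs with linear friction.

We know of no earlier proof of existence for \eqref{sde} out of equilibrium. Hannani and
Olla \cite{HO} prove convergence to equilibrium for the DNLS with a mass conserving noise
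on every site. Eckmann and Wayne \cite{EW} describe the decay of a breather in a
deterministic DNLS chain damped at one end. The closest existence results concern other
models with three or four sites: three strongly pinned oscillators \cite{HM}, three and four
rotors \cite{CEP,CE}, and a three-mode resonant system derived from the nonlinear
Schr\"odinger equation \cite{HLNS}. For longer rotor chains without noise, dissipation rates
are estimated in \cite{CEW,DLS}. Theorem~\ref{main1} has no restriction on the size of the
lattice, its dimension, or the differences of temperature and chemical potential.

As in the work of Rey-Bellet and Thomas \cite{RT}, at high energy the
dynamics is governed by its zero temperature part. They rescale to a fixed energy surface
and show, site by site, that the boundary cannot stay at rest. A compactness argument makes the
dissipation uniform, and $e^{\theta H}$ becomes a Liapunov function for every
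$\theta<1/T_{\max}$, where $T_{\max}=\max_bT_b$.

For the DNLS the rescaled dynamics converges to uncoupled oscillators, and the limit shows
no dissipation in the bulk. The dissipation appears at a higher order. A breather of mass
$r$ rotates with frequency $r$ and has an amplitude of order $r^{1/2-\ell}$ at distance
$\ell$. A reservoir at that distance therefore removes mass at a rate of order
$r^{2-2\ell}$. This is far smaller than the fluctuations of $H$, so we have to work
with a quantity which does not feel these fluctuations. In addition, any number of sites may
be large at once, with resonant frequencies.

We proceed in two steps. First we fix a unit vector $u$ in the space of actions
$I=(I_j)$. Near the ray through $u$ the frequency vector is almost parallel to $u$.
The resonances which occur on this ray therefore leave the linear form $J=u\cdot I$
unchanged. We correct $J$ to a function whose drift is, to leading order, the zero
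temperature dissipation, and we show layer by layer that this dissipation is not zero.
In the second step we cover the sphere of directions by finitely many small caps, and we add the
exponentials of the corresponding functions. The weights are chosen so that each term is
negligible before it reaches the edge of its cap. No description of the resonances is needed.

Several ingredients come from earlier work. Correctors which remove fast oscillations from
a Liapunov function are used in \cite{HM,CEP}, and a sum of cut-off exponentials is used in
\cite{CE}. The locality of lattice normal forms goes back at least to \cite{BFG}, and it is
applied to dissipation rates in \cite{CEW}. Confining the actions by one linear form and a
convex function is Lochak's idea \cite{Lo}. Condition {\bf H2} is related to the
controllability condition of \cite{CEHR}. It excludes, for example, a square with a single
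reservoir at a corner, and we make no claim in that case. All our constants depend on the
lattice.

Section~\ref{results} contains the precise statements. In Section~\ref{sec:liap} we compute
the dissipation near a ray (Proposition~\ref{local}), construct the Liapunov function
(Theorem~\ref{liap}), and bound the life time of a breather from below.
Section~\ref{sec:control} deals with smoothness and irreducibility, and
Section~\ref{sec:proof} completes the proofs.

\section{The Markov Process and the Results}\label{results}

We use the Poisson bracket
$\{f,g\}=i\sum_j(\partial_jf\,\bar\partial_jg-\bar\partial_jf\,\partial_jg)$.
The generator of \eqref{sde} is
\begin{equation}\label{gen}
Lf=\{f,H\}+\sum_{b\in B}\gamma_b\Big(-(\bar\partial_bH-\mu_bz_b)\partial_bf
-(\partial_bH-\mu_b\bar z_b)\bar\partial_bf+2T_b\,\partial_b\bar\partial_bf\Big).
\end{equation}
For real $f$ we have $L\varphi(f)=\varphi'(f)Lf+\varphi''(f)\Gamma(f)$, where
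\[
\Gamma(f)=2\sum_{b\in B}\gamma_bT_b\,\partial_bf\,\bar\partial_bf\ \ge0 .
\]
We measure the size of $z$ by the Euclidean norm of the actions,
\[
R=|I|=\Big(\sum_j|z_j|^4\Big)^{1/2},\qquad\text{so that}\qquad H=\tfrac12R^2+O(R).
\]
The transition probabilities are denoted by $P_t(z,\cdot)$, and
$\|\nu-\nu'\|=\sup_A|\nu(A)-\nu'(A)|$. The letters $c$ and $C$ stand for positive constants
which may change from line to line.

\begin{theorem}\label{main}
Assume {\bf H1} and {\bf H2}. The solutions of \eqref{sde} exist for all times and form a
positive Harris recurrent process. Its unique invariant probability measure $\pi$ has a
smooth density and full support. For every $0<\theta<1/T_{\max}$ we have
$\int e^{\theta H}d\pi<\infty$, and there are constants $c,C$ such that, for all $z$ and $t\ge0$,
\begin{equation}\label{rate}
\|P_t(z,\cdot)-\pi\|\le C\,e^{\theta H(z)}\,e^{-ct^\alpha},\qquad
\alpha=\min\Big\{1,\frac2{2D-1}\Big\}.
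\end{equation}
\end{theorem}

Theorem~\ref{main1} follows, since a positive Harris recurrent process obeys the law of large
numbers for every $f\in L^1(\pi)$ and every initial condition. The Gibbs case shows that the
threshold $1/T_{\max}$ for the moments cannot be raised.

\begin{theorem}\label{life}
Assume {\bf H1} and {\bf H2}. Let $j\in\Lambda_\ell$ with $\ell\ge1$, and start the process
from $z_j=\sqrt r$, with $z_k=0$ for $k\neq j$. There is $c>0$ such that, for all large $r$,
\[
\bP\big\{I_j(t)\ge r/2\ \text{ for all } t\le c\,r^{2\ell-1}\big\}\ge1-e^{-cr^2}.
\]
In particular, if $D\ge2$, no bound of the form \eqref{rate} holds with $\alpha>2/(2D-1)$.
\end{theorem}

For $D\ge2$ the two theorems say that the worst relaxation time among initial conditions
with $R=r$ is of order exactly $r^{2D-1}$. The simulations of \cite{ICOPP} found relaxation
times which grow exponentially with the mass of the breather. On a fixed lattice with these
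reservoirs, such growth must eventually give way to a power law.

A second common model, the classical limit of the open Bose--Hubbard chain \cite{BMMK},
replaces the second line of \eqref{sde} by
\begin{equation}\label{lin}
dz_b=i\bar\partial_bH\,dt-\gamma_bz_b\,dt+\sqrt{\gamma_bT_b}\,d\omega_b,\qquad b\in B .
\end{equation}
Here $T_b$ is the mean density imposed by the reservoir.

\begin{theorem}\label{mainlin}
For the reservoirs \eqref{lin}, Theorem~\ref{main} holds with $e^{\theta H}$ replaced by
$e^{\theta R}$ and with $\alpha=1/(2D)$.
\end{theorem}

Theorem~\ref{main} rests on three properties.
\begin{itemize}
\item {\bf Smoothing}: the process has smooth transition densities.
\item {\bf Accessibility}: $P_t(z,O)>0$ for all $t>0$, all $z$ and all non-empty open sets $O$.
\item {\bf Liapunov function}: there is a function $W$, with $\log W$ of order $R^2$, such that
$LW\le-cR^{3-2D}W$ outside a compact set.
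\end{itemize}
The first two are direct consequences of {\bf H2}. The third is the main point of the paper.

\section{Liapunov Function and Life Time of Breathers}\label{sec:liap}

\subsection{Scaling and Propagation to the Reservoirs}

Let $\Sigma=\{u\in[0,\infty)^\Lambda:|u|=1\}$. For $U\subset\Sigma$ let
$\cC(U)=\{z\ne0:I/R\in U\}$. In this subsection and the next we fix $u\in\Sigma$ and put
\[
J=u\cdot I,\qquad S=\{j:u_j>0\},\qquad \ell_j=\dist(j,S),\qquad \ell=\min_{b\in B}\ell_b\le D .
\]
We also need the torus $\bT=\{z:I=u\}$. On $\bT$ we have $J=1$, and $z_j\neq0$ exactly when
$j\in S$.

Let $\cA$ be the algebra of functions $P(z,\bar z)/Q(I)$, where $P$ is a polynomial and $Q$ is a
homogeneous polynomial with $Q(u)\ne0$. It is stable under differentiation. We call $f$
homogeneous of \emph{degree} $a$ if $f(\sqrt s\,z)=s^af(z)$ for $s>0$. Thus $z_j$, $J$, $H_1$
and $H_0$ have degrees $\frac12$, $1$, $1$ and $2$, and the degree of a bracket is the sum of
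the degrees minus one. An element of degree $a$ is smooth and bounded by $CR^a$ on $\cC(U)$,
if $U$ is a small enough neighborhood of $u$ in $\Sigma$. We also use formal series of
homogeneous elements whose degrees decrease to $-\infty$. The symbol $O_a$ denotes such a
series, finite or not, all of whose terms have degree at most $a$.

Every $f\in\cA$ is a finite sum of harmonics $f_k$, $k\in\mathbf Z^\Lambda$, where $f_k$ is
multiplied by $e^{ik\cdot\phi}$ under the rotation $z_j\mapsto e^{i\phi_j}z_j$. We define
\[
X_0f=\{f,H_0\}=\sum_ki(k\cdot I)f_k,\qquad
X_uf=\{f,J\}=\sum_ki(k\cdot u)f_k,\qquad
\Pi f=\sum_{k\cdot u=0}f_k .
\]
We call $f$ \emph{resonant} if $\Pi f=f$ and \emph{oscillating} if $\Pi f=0$. The following
facts are immediate.
\begin{itemize}
\item $\Pi$ commutes with multiplication by a resonant element, and with taking the bracket with one.
\item $\Pi f$ is the time average of $f$ along the flow $z_j\mapsto e^{iu_jt}z_j$. Hence $\Pi f$
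on $\bT$ depends only on the values of $f$ on $\bT$. Also $X_0f=X_uf$ on $\bT$.
\item On oscillating elements $X_0$ has the inverse $X_0^{-1}f=\sum_kf_k/(ik\cdot I)$.
It takes values in $\cA$, preserves reality, lowers the degree by one, and commutes with
multiplication by the $I_j$.
\end{itemize}

\begin{lemma}\label{nf}
There is an automorphism $\tau$ of the algebra of formal series, preserving brackets and
complex conjugation, with the following properties. Put $\tilde H=\tau H$,
$\zeta_j=\tau z_j$, $v_j=\Pi\zeta_j$ and $w_j=\zeta_j-v_j$.
\begin{enumerate}
\item[(i)] $\tau^{\pm1}$ is the identity plus a series of products of derivations of $\cA$,
each derivation lowering the degree by a positive integer.
\item[(ii)] $\tilde H$ is resonant.
\item[(iii)] $w_j=O_{1/2-\ell_j}$, and its term $y_j$ of degree $\frac12-\ell_j$ satisfies
\begin{equation}\label{yj}
y_j=\sum_{s\in S}(h^{\ell_j})_{js}\,u_s^{-\ell_j}z_s\qquad\text{on }\bT .
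\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We take $\tau=\cdots e^{\ad_2}e^{\ad_1}$, where $\ad_mf=\{f,\chi_m\}$ and $\chi_m$ is real of
degree $1-m$. Since $\ad_m$ lowers the degree by $m$, the product is well defined and (i) holds.
Let $f_m$ be the term of degree $2-m$ of $e^{\ad_{m-1}}\cdots e^{\ad_1}H$. Applying $e^{\ad_m}$
changes this term to $f_m-X_0\chi_m$ and does not change the terms of higher degree. The choice
$\chi_m=X_0^{-1}(1-\Pi)f_m$ gives (ii).

Call an element $m$-local if it is a sum of elements each of which depends only on the
variables of a connected set of at most $m+1$ sites. Then $H_0$ is $0$-local and $H_1$ is
$1$-local. The bracket of an $m$-local and an $m'$-local element is $(m+m')$-local, because
functions of disjoint sets of sites commute. The operators $\Pi$ and $X_0^{-1}$ do not enlarge
the set of sites on which a function depends. By induction, $\chi_m$ and the term of degree
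$2-m$ of each intermediate Hamiltonian are $m$-local.

We may take the local pieces of $\chi_m$ to be oscillating, and a non-zero oscillating element
depends on some site of $S$. So $\chi_m$ does not depend on the site $j$ if $m<\ell_j$. It follows
that $\zeta_j=z_j+O_{1/2-\ell_j}$ for $j\notin S$. For these $j$ the function $z_j$ is resonant, so
$w_j=O_{1/2-\ell_j}$. For $j\in S$ we have $y_j=z_j$, which is \eqref{yj}.

Now let $j\notin S$. Applying $\tau$ to Hamilton's equation for $z_j$ gives
\[
\{\zeta_j,\tilde H\}=i\Big(\zeta_j^2\bar\zeta_j+\sum_kh_{jk}\zeta_k\Big).
\]
We keep the oscillating terms of degree $\frac32-\ell_j$. Since $\tilde H$ and $v_j^2\bar v_j$
are resonant, and $\ell_k\ge\ell_j-1$ whenever $h_{jk}\neq0$, we find
\[
X_0y_j=i\Big(2I_jy_j+z_j^2\bar y_j+\sum_{k:\,\ell_k=\ell_j-1}h_{jk}y_k\Big).
\]
On $\bT$ we have $z_j=0$, and so $X_uy_j=i\sum_{k:\,\ell_k=\ell_j-1}h_{jk}y_k$. This equation
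determines the oscillating function $y_j$ on $\bT$. Finally $X_uz_s=iu_sz_s$ and
$(h^{\ell_j})_{js}=\sum_{k:\,\ell_k=\ell_j-1}h_{jk}(h^{\ell_j-1})_{ks}$ for $s\in S$.
Hence \eqref{yj} follows by induction on $\ell_j$.
\end{proof}

For $b\in B$ let $\eta_b$ be the term of degree $\frac12-\ell$ of $w_b$. It is the leading part
of the oscillation which the sites of $S$ induce at $b$. For $\lambda>0$ let $z^\lambda$ be the
vector which agrees with $z$ on $\{s:u_s=\lambda\}$ and vanishes elsewhere. By \eqref{yj},
\begin{equation}\label{eta}
\eta_b=\sum_{\lambda>0}\lambda^{-\ell}(h^\ell z^\lambda)_b\qquad\text{on }\bT,
\end{equation}
both sides being zero if $\ell_b>\ell$. The sum is finite, and its terms are eigenfunctions of
$X_u$ with the distinct eigenvalues $i\lambda$. The next lemma says that the boundary cannot be at rest.

\begin{lemma}\label{prop}
At each point of $\bT$ there are $b\in B$ and $\lambda>0$ with $(h^\ell z^\lambda)_b\ne0$.
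\end{lemma}

\begin{proof}
The set $S$ meets $\Lambda_\ell$ and no earlier layer. Hence the restriction of
$h^\ell z^\lambda$ to $B$ equals $K_1\cdots K_\ell$ applied to the restriction of $z^\lambda$ to
$\Lambda_\ell$. Take $\lambda=u_s$ with $s\in S\cap\Lambda_\ell$. Then $z_s\neq0$, and we conclude
by {\bf H2}.
\end{proof}

\subsection{Dissipation Near a Ray}

\begin{prop}\label{local}
Let $0<\beta<1/T_{\max}$. There are a neighborhood $U$ of $u$ and real functions $F^\pm\in\cA$
such that, on $\cC(U)$ and for $R$ large, $|F^\pm-J|\le C$ and
\begin{align}
LF^++\beta J\,\Gamma(F^+)&\le-cR^{2-2\ell},\label{plus}\\
LF^--\beta J\,\Gamma(F^-)&\ge-CR^{2-2\ell}.\label{minus}
\end{align}
\end{prop}

We first obtain such an estimate up to an error which is very small when the boundary actions
are small. Let $\cI$ be the ideal of $\cA$ generated by the $I_b$, $b\in B$. If $\ell\ge1$, the
elements of $\cI$ vanish on $\bT$ together with their first derivatives.

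\begin{lemma}\label{formal}
Let $\ell\ge1$, $M\ge1$ and $0<\beta<1/T_{\max}$. There is a real $F\in\cA$ with $F=J+O_0$ and
$\partial_bF=O_{1/2-\ell}$ for $b\in B$, such that
\begin{equation}\label{eqformal}
LF+\beta J\,\Gamma(F)=\rho+e+O_{1-2\ell}.
\end{equation}
Here $\rho$ is homogeneous of degree $2-2\ell$ and strictly negative on $\bT$, while
$e\in\cI^M$ and $e=O_1$.
\end{lemma}

\begin{proof}
\emph{Step 1: the generator in the new variables.}
We have $\partial_bf=-i\{f,\bar z_b\}$ and $\bar\partial_bf=i\{f,z_b\}$. So \eqref{gen} is built from
products and brackets, and it transforms simply under $\tau$:
\begin{gather*}
\tilde L=\tau L\tau^{-1}=\{\,\cdot\,,\tilde H\}+\sum_b\gamma_bQ_b(\zeta_b,\zeta_b),\\
\tilde\Gamma(f)=\tau\,\Gamma(\tau^{-1}f)=2\sum_b\gamma_bT_b\{f,\zeta_b\}\{f,\bar\zeta_b\},
\end{gather*}
where
\begin{equation}\label{Q}
\begin{aligned}
Q_b(v,w)f={}&-\big(\{\tilde H,v\}+i\mu_bv\big)\{f,\bar w\}
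-\big(\{\tilde H,\bar v\}-i\mu_b\bar v\big)\{f,w\}\\
&+T_b\{\{f,v\},\bar w\}+T_b\{\{f,\bar v\},w\}.
\end{aligned}
\end{equation}
The terms with $\mu_b$ are one degree lower than those with $\tilde H$, and the terms with $T_b$
are two degrees lower. We insert $\zeta_b=v_b+w_b$ and write $\tilde L=L_0+L_1+L_2$, with
\begin{gather*}
L_0=\{\,\cdot\,,\tilde H\}+\sum_b\gamma_bQ_b(v_b,v_b),\\
L_1=\sum_b\gamma_b\big(Q_b(v_b,w_b)+Q_b(w_b,v_b)\big),\qquad
L_2=\sum_b\gamma_bQ_b(w_b,w_b).
\end{gather*}
These operators preserve reality. By Lemma~\ref{nf}, $L_n$ raises the degree by at most $1-n\ell$.
Since $\tilde H$ and the $v_b$ are resonant,
\begin{equation}\label{struct}
L_0J=0,\qquad \Pi L_0=L_0\Pi,\qquad \Pi L_1J=0 .
\end{equation}
As $v_b=z_b+O_{-1/2}$, the part of $L_0$ which raises the degree by one is $X_0-Y$, where
\[
Y=\sum_b\gamma_bI_b(z_b\partial_b+\bar z_b\bar\partial_b).
\]

\emph{Step 2: the homological equation.}
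Put $M'=M+\ell$. For a real, homogeneous, oscillating $r$ define
\[
\mathcal Gr=-\sum_{n=0}^{M'-1}(X_0^{-1}Y)^nX_0^{-1}r .
\]
The operator $Y$ preserves each harmonic and maps $\cI^n$ into $\cI^{n+1}$, while $X_0^{-1}$
preserves $\cI^n$. So $\mathcal Gr$ is real and oscillating, its degree is one less than that of $r$, and
\begin{equation}\label{hom}
(X_0-Y)\mathcal Gr+r=(YX_0^{-1})^{M'}r\in\cI^{M'} .
\end{equation}
Moreover $\mathcal Gr\in\cI$ if $r\in\cI$.

\emph{Step 3: the corrector.}
Let $f=J+g$ with $g=g_\ell+\dots+g_{2\ell}$, where $g_m$ is real and oscillating of degree $1-m$.
Since $\{J,v_b\}=0$,
\begin{equation}\label{grad}
\{f,\zeta_b\}=-X_u\eta_b+\{g_\ell,z_b\}+O_{-1/2-\ell}=O_{1/2-\ell}.
\end{equation}
By \eqref{struct},
\[
E:=\tilde Lf+\beta J\tilde\Gamma(f)=\big(L_0g+L_1J\big)
+\big(L_1g+L_2J+\beta J\tilde\Gamma(f)\big)+L_2g .
\]
The first group is oscillating and $O_{2-\ell}$. The second group is $O_{2-2\ell}$, and its term of
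degree $2-2\ell$ involves no $g_m$ other than $g_\ell$. The last term is $O_{1-2\ell}$.

Hence, for $\ell\le m\le2\ell$, the term of degree $2-m$ of $E$ has the form $(X_0-Y)g_m+r_m$.
Here $r_m$ depends only on $g_\ell,\dots,g_{m-1}$, and $r_m$ is oscillating if $m<2\ell$. We define
successively $g_m=\mathcal G(1-\Pi)r_m$. By \eqref{hom},
\begin{equation}\label{E}
E=\rho+e_0+O_{1-2\ell},\qquad \rho=\Pi r_{2\ell},\qquad e_0\in\cI^{M'},\quad e_0=O_{2-\ell}.
\end{equation}

\emph{Step 4: the sign of $\rho$.}
The first of the $r_m$ is the leading term of $L_1J$,
\[
r_\ell=-\sum_b\gamma_b\big(\{H_0,z_b\}\{J,\bar\eta_b\}+\{H_0,\bar z_b\}\{J,\eta_b\}\big).
\]
Since $\{H_0,z_b\}=-iI_bz_b$, we have $r_\ell\in\cI$, and therefore $g_\ell\in\cI$. The term of
degree $2-2\ell$ of $L_1g$ is a first order operator applied to $g_\ell$, so it vanishes on $\bT$. The
same is true of $\{g_\ell,z_b\}$ in \eqref{grad}. The leading term of $L_2J$ is
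\[
-\sum_b\gamma_b\big(X_0\eta_b\,X_u\bar\eta_b+X_0\bar\eta_b\,X_u\eta_b\big),
\]
which equals $-2\sum_b\gamma_b|X_u\eta_b|^2$ on $\bT$. Using \eqref{grad} and \eqref{eta} we obtain,
on $\bT$,
\begin{equation}\label{rho}
\begin{aligned}
\rho&=-2\sum_b\gamma_b(1-\beta T_b)\,\Pi|X_u\eta_b|^2\\
&=-2\sum_b\gamma_b(1-\beta T_b)\sum_{\lambda>0}\lambda^{2-2\ell}\,|(h^\ell z^\lambda)_b|^2 .
\end{aligned}
\end{equation}
This is strictly negative by Lemma~\ref{prop}.

\emph{Step 5: return to the original variables.}
Let $\hat F=\tau^{-1}f$. Then $\hat F=J+O_0$. By \eqref{grad}, $\partial_b\hat F=O_{1/2-\ell}$, so
$\Gamma(\hat F)=O_{1-2\ell}$. Since $\tau^{-1}J=J+O_0$,
\[
L\hat F+\beta J\,\Gamma(\hat F)=\tau^{-1}E+O_{1-2\ell}.
\]
In $\tau^{-1}e_0$, a term of degree at least $2-2\ell$ involves at most $\ell$ derivations. Each of them
maps $\cI^n$ into $\cI^{n-1}$, so such a term lies in $\cI^M$. Thus \eqref{E} gives \eqref{eqformal} for
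$\hat F$. Let $F$ be the finite sum of the terms of $\hat F$ of degree at least $1-2\ell$. Then
$\hat F-F=O_{-2\ell}$, and replacing $\hat F$ by $F$ changes the left side of \eqref{eqformal} by
$O_{1-2\ell}$.
\end{proof}

\begin{remark}
The chemical potentials do not appear in \eqref{rho}, and the temperatures appear only through the
factors $1-\beta T_b$. Without these factors, \eqref{rho} is the leading rate at which $J$ decreases
at zero temperature. The same factors give the condition $\theta<1/T_{\max}$ in \cite{RT}.
\end{remark}

\begin{proof}[Proof of Proposition~\ref{local}]
If $\ell=0$ we take $F^\pm=J$. Then
\[
LJ=-2\sum_b\gamma_bu_bI_b^2+O_1,\qquad \Gamma(J)=2\sum_b\gamma_bT_bu_b^2I_b .
\]
On $\bT$, the term of degree two of $LJ+\beta J\Gamma(J)$ equals
$-2\sum_b\gamma_b(1-\beta T_b)u_b^3<0$. So \eqref{plus} holds by continuity and homogeneity, and
\eqref{minus} is clear.

Let $\ell\ge1$. We set $N=4\ell$ and apply Lemma~\ref{formal} with $M=N+2$. Put
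$x=\max_bI_b/R\le1$. For $U$ small we have, on $\cC(U)$ and for $R\ge1$,
\begin{equation}\label{b1}
R/2\le J\le R,\qquad -CR^{2-2\ell}\le\rho\le-cR^{2-2\ell},\qquad |e|\le CR\,x^{N+2}.
\end{equation}
The error $e$ is absorbed by the strong friction on the boundary. Let
\[
\Psi=\sum_b(I_b/J)^N,\qquad F^\pm=F\pm\Psi .
\]
Then $|F^\pm-J|\le C$. The function $J$ does not depend on the sites of $B$, and $|LJ|\le CR$. Also
$LI_b\le-2\gamma_bI_b^2+C(\sqrt{I_bR}+1)$ and $\Gamma(I_b)=2\gamma_bT_bI_b$. Therefore
\[
L(I_b/J)^N\le J^{-N}I_b^{N-1}\Big(-2N\gamma_bI_b^2+C(\sqrt{I_bR}+1)\Big).
\]
If $I_b\ge R^{1/2}$ and $R$ is large, the first term in the parentheses dominates. If $I_b\le R^{1/2}$,
all terms on the right are $O(R^{(1-N)/2})$. Hence there is $c_1>0$ such that
\begin{equation}\label{b2}
L\Psi\le-c_1R\,x^{N+1}+CR^{1-2\ell}.
\end{equation}
Next, $|\partial_b\Psi|\le CR^{-1/2}x^{N-1/2}$ and $|\partial_bF|\le CR^{1/2-\ell}\le CR^{-1/2}$.
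Distinguishing again between $x\ge R^{-1/2}$ and $x\le R^{-1/2}$, we get
\begin{equation}\label{b3}
J\,|\Gamma(F^\pm)-\Gamma(F)|\le Cx^{N-1/2}\le CR^{3/4}x^{N+1}+CR^{1-2\ell}.
\end{equation}
Since $u_b=0$ for all $b\in B$, we can make $x$ as small as we wish by shrinking $U$. For small $U$ and
large $R$, the negative term in \eqref{b2} then dominates both $|e|$ and the first term on the right of
\eqref{b3}. Now \eqref{plus} follows from \eqref{eqformal} and \eqref{b1}--\eqref{b3}. So does
\eqref{minus}, because $J\Gamma(F)\le CR^{2-2\ell}$.
\end{proof}

\subsection{The Liapunov Function}

\begin{theorem}\label{liap}
Let $0<\beta<1/T_{\max}$ and $\epsilon>0$. There is a smooth function $W\ge1$ such that, for $R$ large,
\begin{equation}\label{W}
e^{\beta R^2/2}\le W\le e^{(1+\epsilon)^2\beta R^2/2},\qquad LW\le-cR^{3-2D}\,W .
\end{equation}
\end{theorem}

\begin{proof}
Fix $\beta_1$ with $\beta<\beta_1<1/T_{\max}$. For each $u\in\Sigma$ let $U_u$ and $F_u=F^+$ be given by
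Proposition~\ref{local} for $\beta_1$. The closed cap $\{v\in\Sigma:\kappa\,u\cdot v\ge1\}$ shrinks to $u$
as $\kappa\downarrow1$. So we can choose $\kappa_u\in(1,1+\epsilon)$, with $\kappa_u^2\beta<\beta_1$, such that
this cap is a compact subset of the interior of $U_u$. The open caps $\{v:\kappa_u\,u\cdot v>1\}$ cover the
compact set $\Sigma$. We select a finite subcover, labeled by $a$. There is then $\delta>0$ with
\begin{equation}\label{cover}
\max_a\kappa_aJ_a\ge(1+3\delta)R\qquad\text{for all }z .
\end{equation}
Let $\varphi:\mathbf R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[1+\delta,\infty)$.
For $R$ large we define
\[
W=\sum_a\varphi_aW_a,\qquad \varphi_a=\varphi(\kappa_aJ_a/R),\qquad
W_a=\exp\big(\tfrac12\beta\kappa_a^2F_a^2\big),
\]
and we extend $W$ to a smooth function $W\ge1$ on $\C^\Lambda$. Since $|F_a-J_a|\le C$, Eq.~\eqref{cover} gives
\begin{equation}\label{Wlow}
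W\ge\exp\big(\tfrac12\beta((1+3\delta)R-C)^2\big).
\end{equation}
Together with $\kappa_aJ_a\le\kappa_aR$ and $\kappa_a<1+\epsilon$, this yields the two bounds on $W$.

On the support of $\varphi_a$, and for $R$ large, $\beta\kappa_a^2F_a+1/F_a\le\beta_1J_a$. So by \eqref{plus}
and $\ell\le D$,
\[
LW_a=\beta\kappa_a^2F_aW_a\Big(LF_a+\big(\beta\kappa_a^2F_a+1/F_a\big)\Gamma(F_a)\Big)
\le-cR^{3-2D}W_a .
\]
The remaining terms of $LW$ contain a derivative of some $\varphi_a$. They are supported where
$R\le\kappa_aJ_a\le(1+\delta)R$, and there they are bounded by
\[
CR^C\exp\big(\tfrac12\beta((1+\delta)R+C)^2\big).
\]
By \eqref{Wlow} this is at most $e^{-cR^2}W$ for large $R$, and \eqref{W} follows.
\end{proof}

In particular $LW\le C$ everywhere and $W$ has compact sublevel sets, so the process does not explode.

\begin{proof}[Proof of Theorem~\ref{life}]
Fix $0<\beta<1/T_{\max}$ and apply Proposition~\ref{local} to the unit vector $u$ supported at $j$, so that
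$J=I_j$. Choose $\epsilon\in(0,\frac14)$ so small that the closure of
\[
O_r=\{I_j>(1-2\epsilon)r,\ R<(1+2\epsilon)r\}
\]
lies in $\cC(U)$. This condition does not depend on $r$. Let $\sigma$ be the exit time from $O_r$, and let $W$ be
given by Theorem~\ref{liap} for this $\epsilon$.

For large $r$ we have $LW\le0$ on $O_r$. By optional stopping and \eqref{W}, the probability of leaving through
$R=(1+2\epsilon)r$ is at most
\[
\exp\big(\tfrac12\beta r^2[(1+\epsilon)^2-(1+2\epsilon)^2]\big).
\]
Next let $G=\exp(-\beta rF^-/2)$. Since $J\ge r/2$ on $O_r$, Eq.~\eqref{minus} gives there
\[
LG=-\tfrac12\beta r\,G\big(LF^--\tfrac12\beta r\,\Gamma(F^-)\big)\le Cr^{3-2\ell}G .
\]
So the probability of leaving through $I_j=(1-2\epsilon)r$ before time $t$ is at most
\[
\exp\big(Cr^{3-2\ell}t-\beta\epsilon r^2+Cr\big).
\]
For $t=cr^{2\ell-1}$ with $c$ small, the two bounds show that $\bP\{\sigma\le t\}\le e^{-cr^2}$.

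Finally take $\ell=D$ and $t=cr^{2D-1}$. As $r\to\infty$ the left side of \eqref{rate} tends to $1$, since
$\pi\{I_j\ge r/2\}\to0$. The right side is $\exp(O(r^2)-c'r^{(2D-1)\alpha})$, which tends to $0$ if
$\alpha>2/(2D-1)$.
\end{proof}

\subsection{Reservoirs with Linear Friction}

\begin{prop}\label{liaplin}
Let $L$ be the generator for the reservoirs \eqref{lin}, and let $0<\beta<1/T_{\max}$ and $\epsilon>0$.
There is a smooth $W\ge1$ such that, for $R$ large,
\[
e^{\beta R}\le W\le e^{(1+\epsilon)\beta R},\qquad LW\le-cR^{1-2D}\,W .
\]
\end{prop}

\begin{proof}
Fix $\beta<\beta_1<1/T_{\max}$ and $u\in\Sigma$. We repeat the proof of Lemma~\ref{formal}, now allowing $\ell=0$.
In \eqref{Q} the terms with $\tilde H$ are absent and $\mu_b=-1$. The relations \eqref{struct} still hold. The
leading part of $L_0$ is $X_0$, which can be inverted exactly. The operators $L_1$ and $L_2$ raise the degree by at
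most $-\ell$ and $-2\ell$.

Take $f=J+g$, where $g=g_{\ell+1}+\dots+g_{2\ell+1}$ and $g_m$ is real and oscillating of degree $1-m$. Then
$L_0g+L_1J$ is oscillating and $O_{1-\ell}$, while $L_1g+L_2g=O_{-2\ell}$. Also
$\{f,\zeta_b\}=-X_u\eta_b+O_{-1/2-\ell}$. Choosing the $g_m$ successively by means of $X_0^{-1}$, we obtain
$\tilde Lf+\beta_1\tilde\Gamma(f)=\rho+O_{-2\ell}$, where
\[
\rho=\Pi\sum_b\gamma_b\big(-i\eta_bX_u\bar\eta_b+i\bar\eta_bX_u\eta_b+2\beta_1T_b|X_u\eta_b|^2\big)
\]
has degree $1-2\ell$. By \eqref{eta}, on $\bT$,
\[
\rho=-2\sum_b\gamma_b\sum_{\lambda>0}\lambda^{1-2\ell}(1-\beta_1T_b\lambda)\,|(h^\ell z^\lambda)_b|^2 .
\]
Only values $\lambda\le1$ occur, so $\rho<0$ on $\bT$ by Lemma~\ref{prop}. Let $F_u$ be the sum of the terms of
$\tau^{-1}f$ of degree at least $-2\ell$. On a cone around $u$, and for $R$ large, we then have $|F_u-J|\le C$ and
\[
LF_u+\beta_1\Gamma(F_u)\le-cR^{1-2\ell}.
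\]

We now choose $\kappa_a$ and $\varphi_a$ as in the proof of Theorem~\ref{liap}, and put
$W_a=\exp(\beta\kappa_aF_a)$ and $W=\sum_a\varphi_aW_a$. On the support of $\varphi_a$,
\[
LW_a=\beta\kappa_aW_a\big(LF_a+\beta\kappa_a\Gamma(F_a)\big)\le-cR^{1-2D}W_a .
\]
The terms with a derivative of $\varphi_a$ are at most $CR^Ce^{\beta(1+\delta)R}$, whereas
$W\ge c\,e^{\beta(1+3\delta)R}$. The proposition follows.
\end{proof}

\section{Smoothing and Accessibility}\label{sec:control}

This section applies to both kinds of reservoirs. Let $\xi_m\in\C^{\Lambda_m}$ be the restriction of $z$ to the
$m$-th layer. For $1\le m\le D$ the equations of motion have the form
\begin{equation}\label{layers}
\dot\xi_m=iK_m^*\xi_{m-1}+G_m(\xi_m,\xi_{m+1}),
\end{equation}
where $G_m$ is a polynomial in the real and imaginary parts of its arguments, and $\xi_{D+1}$ is absent. By {\bf H2}
each $K_m^*$ is onto. The noise is additive and non-degenerate in $\xi_0$.

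\begin{prop}\label{horm}
The process has transition densities $p_t(z,z')$ which are smooth on
$(0,\infty)\times\C^\Lambda\times\C^\Lambda$. Every invariant probability measure has a smooth density.
\end{prop}

\begin{proof}
By H\"ormander's theorem \cite{Ho,IK} it suffices to show that the noise fields and their iterated brackets with the
drift $V$ span the tangent space at each point. Let $\mathcal M$ be the module which they generate over the smooth
functions. It is stable under taking the bracket with $V$, and it contains the constant fields of layer $0$.

Suppose that $\mathcal M$ contains the constant fields of the layers $0,\dots,m-1$, and let $\xi\in\C^{\Lambda_{m-1}}$
be constant. By \eqref{layers}, $[\xi,V]$ has the component $iK_m^*\xi$ in layer $m$ and no component in deeper layers.
Since $K_m^*$ is onto, $\mathcal M$ contains the constant fields of layer $m$. We conclude by induction.
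\end{proof}

\begin{prop}\label{access}
We have $P_t(z,O)>0$ for all $t>0$, all $z$ and all non-empty open sets $O$.
\end{prop}

\begin{proof}
Let $z'\in O$. By the support theorem \cite{SV} it suffices to join $z$ to $z'$ in time $t$ by a smooth path which
satisfies \eqref{layers} for $1\le m\le D$. The control is then read off from the equation for $\xi_0$.

Let $z^0(s)$ and $z^1(s)$ be the solutions of Hamilton's equations with $z^0(0)=z$ and $z^1(t)=z'$. Call a smooth path
in one layer admissible if it agrees with $z^0$ near $s=0$ and with $z^1$ near $s=t$. Choose any admissible $\xi_D$.
Given admissible $\xi_D,\dots,\xi_m$, Eq.~\eqref{layers} is an affine equation for $\xi_{m-1}$. A right inverse of $K_m^*$
gives a smooth solution on $[0,t]$, and $z^0$, $z^1$ give solutions near the two ends. A partition of unity in $s$
combines these into an admissible solution. After $D$ steps the path is complete.
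\end{proof}

\section{Proof of Theorems \ref{main} and \ref{mainlin}}\label{sec:proof}

By Proposition~\ref{horm} there are non-empty open sets $O$, $O'$ such that $p_1\ge c$ on $O\times O'$. The function
$z\mapsto P_1(z,O)$ is lower semicontinuous, and it is positive by Proposition~\ref{access}. So for each compact set $K$
there is $c_K>0$ with
\begin{equation}\label{small}
P_2(z,dz')\ge c_K\mathbf 1_{O'}(z')\,dz'\qquad\text{for all } z\in K .
\end{equation}
Thus compact sets are small, and the skeleton chain $P_2$ is irreducible. We use the following result of Douc, Fort and
Guillin \cite[Section 3]{DFG}. The linear case is due to Down, Meyn and Tweedie \cite{DMT}.

\begin{theorem}\label{DFG}
Consider a non-explosive diffusion which satisfies \eqref{small}. Suppose that there are a smooth function $W\ge1$, a
compact set $K$, and an increasing, concave, differentiable function $\phi:[1,\infty)\to(0,\infty)$ such that
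\[
LW\le-\phi(W)+C\mathbf 1_K .
\]
Then the process is positive Harris recurrent, its invariant probability measure $\pi$ is unique, and
$\int\phi(W)\,d\pi<\infty$. If $\phi(s)=cs$, then $\|P_t(z,\cdot)-\pi\|\le CW(z)e^{-c't}$ for some $c'>0$. If
$\phi'(s)\to0$ as $s\to\infty$, then
\[
\|P_t(z,\cdot)-\pi\|\le\frac{CW(z)}{\phi(\Phi^{-1}(t))},\qquad \Phi(s)=\int_1^s\frac{ds'}{\phi(s')} .
\]
\end{theorem}

Let $W$ be given by Theorem~\ref{liap}. If $D=1$, the hypothesis of Theorem~\ref{DFG} holds with $\phi(s)=cs$. If
$D\ge2$, it holds with
\[
\phi(s)=\frac{cs}{(p+1+\log s)^{p}},\qquad p=D-\tfrac32,
\]
because $\log W$ is of order $R^2$. This $\phi$ is increasing and concave on $[1,\infty)$, and $\Phi(s)$ grows like
$(\log s)^{p+1}$. Hence
\[
\phi(\Phi^{-1}(t))\ge c\exp\big(ct^{1/(p+1)}\big),\qquad \frac1{p+1}=\frac2{2D-1}.
\]
In both cases we obtain positive Harris recurrence and a unique $\pi$. By Propositions~\ref{horm} and \ref{access}, $\pi$
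has a smooth density and full support.

Now fix $0<\theta<1/T_{\max}$ and recall that $H=R^2/2+O(R)$. If we construct $W$ with $\theta<\beta<1/T_{\max}$, then
$e^{\theta H}\le C\phi(W)$, and so $\int e^{\theta H}d\pi<\infty$. If we construct $W$ with $(1+\epsilon)^2\beta<\theta$, then
$W\le Ce^{\theta H}$, and we obtain \eqref{rate}. This proves Theorem~\ref{main}.

For the reservoirs \eqref{lin} we use Proposition~\ref{liaplin} instead. Now $\log W$ is of order $R$, so the same argument
applies with $p=2D-1$ and gives $\alpha=1/(2D)$. This proves Theorem~\ref{mainlin}. \qed

\end{document}
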